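\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\TV}{D_{\mathrm{TV}}}
\newcommand{\Lop}{\mathsf{L}}
\newcommand{\Hop}{\mathsf{H}}
\newcommand{\fil}{\mathcal{F}}
\newcommand{\bT}{\overline{T}}
\newcommand{\til}{\widetilde}
\newcommand{\e}{\varepsilon}

\title[Cutoff for inhomogeneous ASEP]{The Product Condition Characterizes Cutoff for Inhomogeneous ASEP}
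\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the exclusion process with $k$ particles on a segment of $N$ sites, in which particles cross the bond $x$ to the right at rate $r(x)$ and to the left at rate $\ell(x)$. The rates are arbitrary, apart from a uniform drift: $\ell(x)\le q\,r(x)$ for a fixed $q<1$. We prove that a sequence of such processes exhibits cutoff if and only if the product of the spectral gap and the mixing time diverges. This settles Peres's question on the product condition for this class, for any number of particles. We also determine the gap and the mixing time up to constants, which makes the criterion explicit, and we deduce cutoff for biased card shuffling with general rates.

The main tool is the observation of Corwin and Tsai that the G\"artner transform survives bond inhomogeneities. We use it far from the perturbative regime, to control the backward motion of the height function by bounds that do not involve $N$.
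\end{abstract}

\maketitle

\section{Introduction}

This article concerns the mixing of the Asymmetric Simple Exclusion Process (ASEP) on a segment, when the jump rates change from bond to bond in an arbitrary way. We ask when the convergence to equilibrium is abrupt, that is, when there is cutoff.

A sequence of reversible Markov chains can have cutoff only if its mixing time is much larger than its relaxation time. This is the \textbf{product condition}. Peres asked in 2004 for which natural families it is also sufficient. It is not sufficient in general, by examples of Aldous and Pak; see \cite[Chapter~18]{LP}. It is sufficient for birth-and-death chains \cite{DLP}, for random walks on trees \cite{BHP}, and for the symmetric exclusion process with reservoirs \cite{Salez}. Recently Hermon, Kozma and Salez \cite{HKS} proved cutoff for the conservative symmetric exclusion process on a wide class of networks. For ASEP with more than one particle, the cutoff theorems that we know of in the literature require homogeneous rates in the bulk. Here we prove that the product condition is sufficient for every ASEP on a segment with a uniform drift.

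We begin with the model. There are $N$ sites $1,\ldots,N$ and $k$ particles, $1\le k\le N-1$, with at most one particle per site. We put $m:=N-k$. For $1\le x\le N-1$, the bond $x$ joins the sites $x$ and $x+1$. A particle crosses it to the right at rate $r(x)>0$ and to the left at rate $\ell(x)>0$, provided that the target site is empty.

Write $\eta(y)\in\{0,1\}$ for the occupation of the site $y$. We encode a configuration by its \textbf{height function}
\[
 h(x):=\sum_{y=1}^x\big(1-2\eta(y)\big),\qquad 0\le x\le N.
\]
A jump to the right across the bond $x$ raises a valley (local minimum) of $h$ at $x$ by $2$. A jump to the left lowers a peak (local maximum) by $2$. The lowest and the highest height functions are
\[
 \vee(x):=|x-k|-k,\qquad \wedge(x):=m-|x-m|.
\]
They correspond to all particles being packed to the left and to the right, respectively. The \textbf{depth} of $h$ at $x$ is $d_h(x):=\frac12(\wedge(x)-h(x))$. For $x\le m$ it is the number of particles in $[1,x]$, and for $x\ge m$ it is the number of holes in $(x,N]$. Hence $d_h$ is unimodal, with maximum $\delta(h):=d_h(m)$, and $h=\wedge$ if and only if $\delta(h)=0$. The depth of $\vee$ is
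\[
 n(x):=\min(x,\,N-x,\,k,\,m).
\]

The process $(h_t)_{t\ge0}$ is reversible with respect to $\pi(h)\propto\prod_x(\ell(x)/r(x))^{d_h(x)}$. Let $\trel$ be the inverse of its spectral gap, and let
\[
 \TV(t):=\max_h\big\|\Pr_h[h_t\in\cdot\,]-\pi\big\|_{\mathrm{TV}},\qquad
 \tmix(\e):=\inf\{t:\TV(t)\le\e\},\qquad \tmix:=\tmix(\tfrac14).
\]
A sequence of processes has \textbf{cutoff} if $\tmix(\e)/\tmix\to1$ for every $\e\in(0,1)$. Along a sequence, $k$ and the rates may depend on $N$ in any way, subject to the following.

\begin{assumption}\label{assu}
For a fixed $q\in(0,1)$, we have $\ell(x)\le q\,r(x)$ at every bond $x$.
\end{assumption}

\begin{remark}
\begin{enumerate}[label=(\alph*),leftmargin=7ex]
\item[]
\item The rates need not be bounded above or below, and they need not have any averaging property. In particular, there need not be a hydrodynamic limit.
\item The ratio $\ell(x)/r(x)$ may vary with $x$. When it is constant, the process is the inhomogeneous ASEP of Corwin and Tsai \cite{CT}, placed on a segment.
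\end{enumerate}
\end{remark}

Our results are expressed through two time scales,
\begin{equation}\label{eq:R}
 R_0:=\max_x\frac1{r(x)},\qquad R:=\sum_x\frac1{r(x)}+\max_x\frac{n(x)}{r(x)}.
\end{equation}
The sum in $R$ is the order of the time that one particle needs to cross the segment. The maximum is the order of the time needed to empty the worst queue. The following examples show how the ratio $R/R_0$ can behave.

\begin{example}[Bounded rates]\label{ex:bdd}
If $r$ is bounded above and below by positive constants, then $R/R_0$ is of order $N$, for every $k$.
\end{example}

\begin{example}[Power law]\label{ex:power}
Let $r(x)=\min(x,N-x)^\gamma$ with $\gamma\ge0$. For every $k$, the ratio $R/R_0$ is of order $N^{1-\gamma}$ if $\gamma<1$, of order $\log N$ if $\gamma=1$, and bounded if $\gamma>1$.
\end{example}

\begin{example}[i.i.d.\ rates]
Let the $r(x)$ be i.i.d.\ with any law on $(0,\infty)$, and let $\min(k,m)\to\infty$. A slowest bond $x_*$, with ties broken at random, is uniformly distributed. Hence $R/R_0\ge n(x_*)\to\infty$ in probability.
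\end{example}

Let $T$ be the first time at which $h_t=\wedge$, and let $\bT:=\Ex_\vee[T]$. We now state the main theorem.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{assu}, there is $C=C(q)<\infty$ such that the following hold for all $N$, all $k$ and all rates.
\begin{enumerate}[label=(\alph*),leftmargin=7ex]
\item We have $C^{-1}R_0\le\trel\le CR_0$, and both $\tmix$ and $\bT$ lie in $[C^{-1}R,CR]$.
\item For every $\e\in(0,1)$,
\[
 \big|\tmix(\e)-\bT\big|\le C\,R_0^{1/4}R^{3/4}\log^2\Big(\frac{R}{\e(1-\e)R_0}\Big).
\]
\end{enumerate}
Consequently, for a sequence of such processes,
\[
 \text{cutoff}\quad\Longleftrightarrow\quad \tmix/\trel\to\infty\quad\Longleftrightarrow\quad R/R_0\to\infty.
\]
\end{theorem}

Thus there is always cutoff in Example~\ref{ex:bdd}, and there is cutoff in Example~\ref{ex:power} exactly when $\gamma\le1$.

The \textbf{biased card shuffle} with the same rates is a chain on permutations of $N$ cards. The cards at positions $x$ and $x+1$ are put in increasing order at rate $r(x)$, and in decreasing order at rate $\ell(x)$. Its stationary law is the Mallows measure when $\ell/r$ is constant, and in general it is not reversible. Let $R^*$ be the value of $R$ at $k=\lfloor N/2\rfloor$.

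\begin{corollary}\label{cor:shuffle}
Under Assumption~\ref{assu}, if $R^*/(R_0\log^8N)\to\infty$, then the biased card shuffle has cutoff, at a time of order $R^*$. This applies whenever the distance from a slowest bond to the two ends of the segment is much larger than $\log^8N$, whatever the other rates are. It also applies in Example~\ref{ex:bdd}.
\end{corollary}

\begin{remark}
For $k=1$, the equivalence of cutoff and the product condition is contained in \cite{DLP}. For homogeneous rates, the order of the mixing time was found by Benjamini, Berger, Hoffman and Mossel \cite{BBHM}, and cutoff was proved by Labb\'e and Lacoin \cite{LL19} through the hydrodynamic limit. In that case much finer results than Theorem~\ref{thm:main}(b) are known \cite{BN,Zhang}, and a vanishing bias is treated in \cite{LevinPeres,LL20}. For inhomogeneous rates, Schmid \cite{Schmid} and Lacoin and Yang \cite{LY} bound the order of magnitude of the mixing time in i.i.d.\ environments. These environments may have bonds with a reversed drift, which we exclude. Without bias, cutoff on the segment is due to Lacoin \cite{Lacoin}, and it was extended to inhomogeneous conductances by Yang \cite{Yang} and by Tang and Yang \cite{TY}.
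\end{remark}

\subsection*{Steps in the proof of Theorem~\ref{thm:main}}

As in \cite{BBHM}, mixing is governed by the hitting time $T$, so the task is to show that $T$ is concentrated. If there were no jumps to the left, the expected remaining time $u(h):=\Ex_h[T]$ would decrease at every jump, and concentration would follow from a martingale argument of Aldous \cite{Aldous}. With jumps to the left, $u(h_t)$ can increase, and nothing bounds the number of such jumps per unit time. Moreover, $R/R_0$ may diverge arbitrarily slowly compared with $N$, so we cannot afford to lose even a factor $\log N$.

We take our main tool from Corwin and Tsai \cite{CT}. They observed that G\"artner's exponential transform of the height function \cite{Gartner} still has a linear drift when both rates across each bond are multiplied by an arbitrary factor. The drift is given by the generator of a Bouchaud-type walk plus a potential. In \cite{CT} the factors tend to $1$, and the aim is an SPDE limit. We apply the identity with the factors $r(x)$ themselves, to a reference process that lies below the given one. Exponential weights of this kind have been used for homogeneous mixing problems in \cite{GPR,LevinPeres,LL19}. The proof then has three steps.
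\begin{enumerate}[label=\roman*),leftmargin=30pt]
\item \emph{The height function hardly recedes.} From any initial state, and at most times, the probability that it has dropped by $2M$ somewhere is exponentially small in $M$, with a prefactor that does not involve $N$. A union bound over the peaks would lose a factor $N$. The Green function of the G\"artner operator shows that the contributions of the peaks are summable.
\item \emph{The last $M$ particles cost little time.} Distances are measured here by the travel time of a single particle. In this metric the gap between two consecutive particles has no positive drift while they are apart. So the last particles stay together, and they finish soon after the depth has fallen to $M$.
\item \emph{Concentration.} By i) and ii), the martingale $\Ex[T\,|\,\fil_t]$ has small downward jumps and cannot rise much in a short time. An iteration of John--Nirenberg type shows that it cannot fall much either.
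\end{enumerate}

\subsection*{Further directions}

Our proof uses Assumption~\ref{assu} throughout. We do not know whether the product condition implies cutoff for all nearest-neighbor rates, as it does when $k=1$. We do not expect the window in Theorem~\ref{thm:main}(b) to be optimal: the case $k=1$ and the case of a single very slow bond both suggest $(R_0R)^{1/2}$. For the card shuffle, the factor $\log^8N$ comes from a union bound over $k$, and we have not been able to remove it.

\subsection*{Outline}
Section~\ref{sect:gartner} introduces the reference process and bounds the Green function of its G\"artner operator. Section~\ref{sect:hit} derives first bounds on $T$ and relates $T$ to mixing. Steps i) and ii) are carried out in Sections~\ref{sect:recede} and~\ref{sect:last}. Section~\ref{sect:pf} contains step iii) and completes the proofs.

\subsection*{Notation}
The letters $c$ and $C$ stand for positive constants that depend on $q$ and on nothing else; their values are not fixed. We write $C_N$ for a constant that may also depend on $N$, $k$ and the rates. When no initial state is indicated, the process starts from $\vee$, and $(\fil_t)$ is its filtration.

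We rescale time so that $\min_xr(x)=1$, that is, $R_0=1$. The map $\eta(y)\mapsto1-\eta(N+1-y)$ exchanges particles and holes, and it turns the process into one with $m$ particles and rates $r(N-x)$, $\ell(N-x)$. It preserves $R$, $\delta$ and $T$. We may therefore assume that $k\le m$, and statements about particles have counterparts for holes.

\section{The G\"artner Transform of the Reference Process}\label{sect:gartner}

In this section we set up the comparison with a process whose G\"artner transform has a linear drift, and we estimate the corresponding semigroup.

We use the basic coupling. Each bond $x$ carries two independent Poisson clocks, of rates $r(x)$ and $\ell(x)$. When they ring, $h(x)$ is replaced by
\[
 \min\big(h(x-1),h(x+1)\big)+1\qquad\text{and}\qquad\max\big(h(x-1),h(x+1)\big)-1,
\]
respectively. Both maps are monotone and commute with adding constants. Hence, for two copies driven by the same clocks and any integer $j\ge0$,
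\begin{equation}\label{eq:mono}
 h'_0\ge h_0-2j\quad\Longrightarrow\quad h'_t\ge h_t-2j\quad\text{for all }t.
\end{equation}
In particular $\vee$ is the initial state from which $T$ is stochastically largest.

The \textbf{reference process} $\til h_t$ has the rates $r(x)$ and $q\,r(x)$. We obtain it by adding left clocks of rate $q\,r(x)-\ell(x)$. A left clock never raises a height, so
\begin{equation}\label{eq:compare}
 \til h_0\le h_0\quad\Longrightarrow\quad\til h_t\le h_t\quad\text{for all }t.
\end{equation}
Letting $t\to\infty$ shows that $\pi$ stochastically dominates the stationary law $\til\pi$ of the reference process. The depth profiles are in bijection with the partitions in a $k\times m$ box, and $\til\pi$ gives a partition of size $j$ a weight proportional to $q^j$. Therefore
\begin{equation}\label{eq:top}
 \pi(\wedge)\ge\til\pi(\wedge)\ge\prod_{j\ge1}(1-q^j)=c.
\end{equation}

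The \textbf{G\"artner transform} of a height function is $Z_h(x):=q^{h(x)/2}$. Set
\[
 \Lop f(x):=\sqrt q\,\big(f(x+1)+f(x-1)\big)-(1+q)f(x),\qquad \Hop f(x):=r(x)\,\Lop f(x).
\]
We let $\Hop$ act on functions on $\{1,\ldots,N-1\}$, extended by zero at $0$ and $N$. It generates a walk that jumps from $x$ to each neighbor at rate $\sqrt q\,r(x)$, is killed at rate $\nu\,r(x)$ with $\nu:=(1-\sqrt q)^2$, and is also killed at $0$ and $N$. We write $p_t(x,y)$ for the kernel of $e^{t\Hop}$.

The functions $q^{\pm x/2}$ are annihilated by $\Lop$. Let $\overline Z$ be the solution of $\Lop\overline Z=0$ on $\{1,\ldots,N-1\}$ that has the boundary values common to all $Z_h$. By the maximum principle,
\begin{equation}\label{eq:Zbar}
 0\le\overline Z(y)\le q^{y/2}Z_h(0)+q^{(N-y)/2}Z_h(N).
\end{equation}
The next lemma is the identity of \cite[Section~2]{CT}, in our normalization.

\begin{lemma}\label{lem:gartner}
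For the reference process started from $h$, we have $\Ex[Z_{\til h_t}]=\overline Z+e^{t\Hop}(Z_h-\overline Z)$.
\end{lemma}

\begin{proof}
A direct computation gives
\begin{equation}\label{eq:LZ}
 \Lop Z_h(x)=\begin{cases}-(1-q)Z_h(x)&\text{if $x$ is a valley of $h$},\\ \phantom{-}(1-q)Z_h(x)&\text{if $x$ is a peak of $h$},\\ \phantom{-}0&\text{otherwise}.\end{cases}
\end{equation}
A valley flips at rate $r(x)$, and this multiplies $Z_h(x)$ by $q$. A peak flips at rate $q\,r(x)$, and this multiplies $Z_h(x)$ by $q^{-1}$. So the drift of $Z_{\til h_t}(x)$ equals $r(x)\Lop Z_{\til h_t}(x)$ in all three cases. The boundary values do not change.
\end{proof}

For an interval $I\subset\{1,\ldots,N-1\}$, let $p^I_t$ be the kernel of the walk that is in addition killed on leaving $I$. For $\theta\ge0$ define
\[
 G^I_\theta(x,y):=r(y)\int_0^\infty e^{\theta s}p^I_s(x,y)\,ds.
\]
We omit $I$ when it is the whole of $\{1,\ldots,N-1\}$. Note that $G_0$ is the kernel of $(-\Lop)^{-1}$, and that $G^I_\theta(x,x)\ge1/(1+q)$.

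\begin{lemma}\label{lem:green}
There is $c_0=c_0(q)>0$ such that, if $\theta\le c_0\,r(z)$ for all $z\in I$, then
\[
 G^I_\theta(x,y)\le C\,q^{|x-y|/2}\exp\Big(C\theta\sum_{z\text{ between }x\text{ and }y}\frac1{r(z)}\Big),\qquad x,y\in I.
\]
\end{lemma}

\begin{proof}
We construct a supersolution. Put $v:=(\theta/r)\ind_I$, so that $0\le v\le c_0$, and put $\bar q:=(1+q)/2$. Fix $y$, and let
\[
 \alpha(x):=2\sum_{j\ge0}\bar q^{\,j}v(x+j)\quad\text{for }x>y,\qquad
 \alpha(x):=2\sum_{j\ge0}\bar q^{\,j}v(x-j)\quad\text{for }x<y.
\]
Then $0\le\alpha\le Cc_0$. Define $\varphi(y):=1$ and $\varphi(x):=\sqrt q\,e^{\alpha(x)}\varphi(x')$, where $x'$ is the neighbor of $x$ that is closer to $y$. For $x>y$ we have $\alpha(x)=2v(x)+\bar q\,\alpha(x+1)$. Since $q<\bar q$, for small $c_0$ this gives
\[
 \frac{\Lop\varphi(x)}{\varphi(x)}=q\big(e^{\alpha(x+1)}-1\big)+\big(e^{-\alpha(x)}-1\big)
 \le(1+Cc_0)\,q\,\alpha(x+1)-(1-Cc_0)\,\alpha(x)\le-v(x).
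\]
The case $x<y$ is symmetric. At $y$, again for small $c_0$,
\[
 \Lop\varphi(y)=q\big(e^{\alpha(y+1)}+e^{\alpha(y-1)}\big)-1-q\le-c_0-\tfrac{1-q}2.
\]
Thus $(\Hop+\theta)\varphi\le-\frac{1-q}2\,r(y)\ind_{\{y\}}$ on $I$. As $\varphi>0$, Dynkin's formula for the killed walk gives $G^I_\theta(x,y)\le\frac2{1-q}\varphi(x)$. Finally, the sum of $\alpha$ between $x$ and $y$ is at most $C$ plus $C$ times the sum of $v$ between $x$ and $y$.
\end{proof}

We close this section by showing that the stationary reference process visits $\wedge$ often.

\begin{lemma}\label{lem:avoid}
For the reference process started from $\til\pi$, every $t\ge0$ and every integer $j\ge1$,
\[
 \Pr\big[\til h_{t+i}\ne\wedge\text{ for }i=1,\ldots,j\big]\le Ce^{-cj}.
\]
\end{lemma}

\begin{proof}
The walk generated by $\Hop$ is killed at rate at least $\nu$. By Lemma~\ref{lem:gartner} and Markov's inequality, the reference copies started from $\vee$ and $\wedge$ differ at time $t$ with probability at most $C_Ne^{-\nu t}$. Hence the spectral gap of the reference process is at least $\nu$.

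Let $P$ be its transition operator at time $1$, which is self-adjoint and nonnegative on $L^2(\til\pi)$. If $f(\wedge)=0$, then $\til\pi(f)^2\le(1-\til\pi(\wedge))\|f\|^2$. By \eqref{eq:top},
\[
 \langle f,Pf\rangle\le e^{-\nu}\|f\|^2+(1-e^{-\nu})\til\pi(f)^2\le(1-c)\|f\|^2.
\]
So the restriction of $P$ to the complement of $\wedge$ has norm at most $1-c$, and the claim follows.
\end{proof}

\section{Bounds on the Hitting Time}\label{sect:hit}

Our goal in this section is to determine the orders of $\bT$ and $\trel$, and to reduce the mixing problem to the concentration of $T$. We also need a bound on $T$ from states close to $\wedge$. For such states the relevant quantities are the maximal depth $\delta(h)$ and the \textbf{width}
\[
 \varrho(h):=\sum_{x:\,d_h(x)>0}\frac1{r(x)}.
\]
Define
\[
 \Phi_h(t):=\sum_{y\text{ valley of }h}q^{-d_h(y)-|y-m|/2}\;r(y)\int_t^\infty p_s(m,y)\,ds.
\]

\begin{lemma}\label{lem:trial}
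For every $h$, every $t\ge0$ and every integer $j\ge1$,
\[
 \Pr_h[T>t+j]\le Ce^{-cj}+Cj\big(e^{-c_0t}+\Phi_h(t)\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:compare} it suffices to treat the reference process. Run the copies $\til h_t$ and $\til h^\wedge_t$ from $h$ and $\wedge$, together with a stationary copy. The stationary copy lies below $\til h^\wedge_t$. So by Lemma~\ref{lem:avoid},
\begin{equation}\label{eq:trial}
 \Pr_h[T>t+j]\le Ce^{-cj}+\sum_{i=1}^j\Pr\big[\til h^\wedge_{t+i}=\wedge,\ \til h_{t+i}\ne\wedge\big].
\end{equation}
The difference $Z_{\til h_s}(m)-Z_{\til h^\wedge_s}(m)$ is nonnegative. On the event $\{\til h^\wedge_s=\wedge,\ \til h_s\ne\wedge\}$ it is at least $(q^{-1}-1)Z_\wedge(m)$. By Lemma~\ref{lem:gartner}, this event has probability at most
\begin{equation}\label{eq:trial2}
 C\,e^{s\Hop}(Z_h-Z_\wedge)(m)\big/Z_\wedge(m).
\end{equation}

The function $Z_h-Z_\wedge$ vanishes at $0$ and $N$, so it equals $G_0$ applied to $-\Lop(Z_h-Z_\wedge)$. By \eqref{eq:LZ},
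\[
 Z_h-Z_\wedge\le Z_\wedge(m)\,G_0(\cdot,m)+\sum_{y\text{ valley of }h}Z_h(y)\,G_0(\cdot,y).
\]
We have $Z_h(y)=q^{-d_h(y)-|y-m|/2}Z_\wedge(m)$. Moreover, since $r\ge1$, Lemma~\ref{lem:green} applies with $\theta=c_0$, and
\begin{equation}\label{eq:tail}
 \big(e^{s\Hop}G_0(\cdot,y)\big)(m)=r(y)\int_s^\infty p_{s'}(m,y)\,ds'\le e^{-c_0s}G_{c_0}(m,y).
\end{equation}
We use the equality in \eqref{eq:tail} for the valleys, and the inequality for the term $G_0(\cdot,m)$. This bounds \eqref{eq:trial2} by $C(e^{-c_0s}+\Phi_h(s))$, which is nonincreasing in $s$. Inserting this into \eqref{eq:trial} proves the lemma.
\end{proof}

\begin{proposition}\label{prop:upper}
\begin{enumerate}[label=(\alph*),leftmargin=7ex]
\item[]
\item For every $h$ and $t\ge0$, we have $\Pr_h[T>t]\le C\exp\big(C\delta(h)+C\varrho(h)-ct\big)$.
\item We have $\bT\le CR$.
\end{enumerate}
\end{proposition}

\begin{proof}
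(a) A valley at $y\le m$ uses a particle in $[1,m]$, and a valley at $y>m$ uses a hole in $(m,N]$. So $h$ has at most $2\delta(h)$ valleys. The depth is positive at a valley $y$, and by unimodality it is positive everywhere between $y$ and $m$. Thus \eqref{eq:tail} and Lemma~\ref{lem:green} give
\[
 \Phi_h(t)\le C\,\delta(h)\,q^{-\delta(h)}e^{C\varrho(h)-c_0t}.
\]
For $t\ge2$, apply Lemma~\ref{lem:trial} with both $t$ and $j$ replaced by $\lfloor t/2\rfloor$. For $t<2$ the claim is trivial.

(b) The only valley of $\vee$ is at $k$, where the depth is $k$. Hence
\[
 \Phi_\vee(t)=q^{-k-(m-k)/2}\;r(k)\int_t^\infty p_s(m,k)\,ds.
\]
We split the paths of the walk from $m$ to $k$ according to the minimum $i\in\{1,\ldots,k\}$ of $n(\cdot)$ along the path. A path with minimum $i$ stays in $I_i:=[i,N-i]$ and visits a point $x\in\{i,N-i\}$. For both of these points,
\[
 |m-x|+|x-k|=m-k+2(k-i).
\]
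On $I_i$ we have $r\ge n/R\ge i/R$. So Lemma~\ref{lem:green} applies on $I_i$ with $\theta:=c_0i/R$, and $\theta\sum_z1/r(z)\le c_0i$. By the strong Markov property at the first visit to $x$, these paths contribute to $r(k)\int_t^\infty p_s(m,k)\,ds$ at most
\[
 e^{-\theta t}\sum_{x\in\{i,N-i\}}\frac{G^{I_i}_\theta(m,x)}{G^{I_i}_\theta(x,x)}\,G^{I_i}_\theta(x,k)
 \le C\,q^{(m-k)/2+k-i}\,e^{Ci-c_0it/R}.
\]
Summing over $i$ gives $\Phi_\vee(t)\le C\sum_{i\ge1}e^{i(C-c_0t/R)}$.

In Lemma~\ref{lem:trial}, first take $j$ to be a large constant, and then take $t$ to be a large multiple of $R$. This gives $\Pr_\vee[T>CR]\le\frac12$. The same bound holds from every initial state by \eqref{eq:mono}, and (b) follows by iteration.
\end{proof}

For the lower bound, and again in Section~\ref{sect:last}, we measure positions by the mean travel time of a single particle. Let $\tau(1):=0$ and $\tau(x+1):=\tau(x)+\tau'(x)$, where
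\begin{equation}\label{eq:tau}
 r(x)\tau'(x)=1+\ell(x-1)\tau'(x-1),
\end{equation}
and the last term is absent for $x=1$. By Assumption~\ref{assu} and induction,
\begin{equation}\label{eq:tau'}
 \frac1{r(x)}\le\tau'(x)\le\frac1{(1-q)\,r(x)}\le C.
\end{equation}
Let $x_1(t)<\cdots<x_k(t)$ be the positions of the particles, and write
\[
 \tau(x_j(t))=\tau(x_j(0))+\int_0^tb_j(s)\,ds+\mathcal M_j(t),
\]
where $b_j$ is the drift and $\mathcal M_j$ is a martingale. A particle that is free to jump both ways has drift $1$, by \eqref{eq:tau}. Blocking a jump to the left can only increase the drift, and blocking a jump to the right can only decrease it. Therefore
\begin{equation}\label{eq:drift}
 b_j\ge1\ \text{ if $x_j+1$ is an empty site},\qquad b_j\le1\ \text{ if there is no particle at $x_j-1$}.
\end{equation}
By \eqref{eq:tau'}, the jumps of $\mathcal M_j$ are at most $C$, and $\langle\mathcal M_j\rangle_t\le Ct$.

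\begin{proposition}\label{prop:orders}
\begin{enumerate}[label=(\alph*),leftmargin=7ex]
\item[]
\item We have $\max(1,cR)\le\bT\le CR$, and $\Pr[T>t]\le Ce^{-ct/\bT}$ for all $t\ge0$.
\item For all $s,t\ge0$, we have $\Pr[T>t+s]-Ce^{-cs}\le\TV(t)\le\Pr[T>t]$.
\item We have $c\le\trel\le C$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The depth at $x$ has to fall from $n(x)$ to $0$, and it falls at rate at most $r(x)$. So $\bT\ge n(x)/r(x)$ for every $x$, and in particular $\bT\ge1$. The leftmost particle has to travel from $1$ to $m+1$, and $b_1\le1$ by \eqref{eq:drift}. Optional stopping gives $\bT\ge\tau(m+1)\ge\sum_{x\le m}1/r(x)$. The rightmost hole gives $\bT\ge\sum_{x\ge m}1/r(x)$ in the same way. The upper bound is Proposition~\ref{prop:upper}(b). For the tail, note that $\Pr_h[T>2\bT]\le\frac12$ for every $h$, and iterate.

(b) By \eqref{eq:mono}, all copies of the process agree once the copy started from $\vee$ has reached $\wedge$. This gives the upper bound. For the lower bound, the Markov property at time $t$ gives $\Pr[T>t+s]\le\TV(t)+\Pr_\pi[T>s]$. The last term is at most $Ce^{-cs}$, by \eqref{eq:compare} and Lemma~\ref{lem:avoid}.

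(c) By (b) and Proposition~\ref{prop:upper}(a), $\TV(t)\le C_Ne^{-ct}$. Hence the spectral gap is at least $c$. Now take a bond $x$ with $r(x)=1$, and let $f(h):=\ind_{\{d_h(x)>0\}}$. The Dirichlet form of $f$ is at most $r(x)\pi(f)=\pi(f)$. Its variance is at least $\pi(f)\pi(\wedge)\ge c\,\pi(f)$, by \eqref{eq:top}. Hence the gap is at most $C$.
\end{proof}

\section{Backward Motion of the Height Function}\label{sect:recede}

In this section we show that the height function does not fall far below its initial state, whatever that state is. An individual peak can fluctuate downward, and there may be of order $N$ peaks. However, a peak can stay in place only if it is joined to one end of the segment, or to slow bonds, by a nearly straight slope. Few peaks can do this simultaneously. The following deterministic lemma makes this precise.

\begin{lemma}\label{lem:peaks}
For every height function $h$ and every $x\in\{0,\ldots,N\}$,
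\[
 \sum_{y\text{ peak of }h}q^{|x-y|/2}\,\frac{Z_h(x)}{Z_h(y)}\le\frac2{1-q}.
\]
\end{lemma}

\begin{proof}
For $y\ge x$, the summand equals $q^j$, where $j$ is the number of particles in $(x,y]$. For $y<x$, it equals $q^j$, where $j$ is the number of holes in $(y,x]$. If $y<y'$ are peaks, then $(y,y']$ contains a particle, at $y+1$, and a hole, at $y'$. So on each side of $x$, distinct peaks have distinct exponents $j\ge0$.
\end{proof}

\begin{proposition}\label{prop:recede}
For every initial state $h$, every $M\ge0$ and every $L>0$,
\[
 \int_0^L\Pr_h\big[h_s(x)<h(x)-2M\text{ for some }x\big]\,ds\le C\,q^M(L+R).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:compare} we may replace $h_s$ by $\til h_s$. Suppose that $h-\til h_s>2M$ at some point. Starting there, move repeatedly to a neighbor at which $h$ is larger. The difference $h-\til h_s$ does not decrease along the way. It vanishes at $0$ and $N$, so the climb ends at a peak $y$ of $h$. At this peak $Z_{\til h_s}(y)>q^{-M}Z_h(y)$. By Markov's inequality, the probability in the statement is at most
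\begin{equation}\label{eq:recede}
 q^M\sum_{y\text{ peak of }h}\frac{\Ex[Z_{\til h_s}(y)]}{Z_h(y)}.
\end{equation}

Lemma~\ref{lem:gartner} gives $\Ex[Z_{\til h_s}(y)]\le\overline Z(y)+\sum_xp_s(y,x)Z_h(x)$. We integrate this in $s$, using \eqref{eq:Zbar} and Lemma~\ref{lem:green} with $\theta=0$, and obtain
\[
 \int_0^L\Ex[Z_{\til h_s}(y)]\,ds\le L\sum_{x\in\{0,N\}}q^{|x-y|/2}Z_h(x)+C\sum_{x=1}^{N-1}\frac1{r(x)}\,q^{|x-y|/2}Z_h(x).
\]
Divide by $Z_h(y)$ and sum over the peaks $y$, applying Lemma~\ref{lem:peaks} for each $x$. The result is at most $CL+C\sum_x1/r(x)\le C(L+R)$. Together with \eqref{eq:recede}, this proves the claim.
\end{proof}

\section{The Last Particles}\label{sect:last}

Proposition~\ref{prop:recede} controls errors in height, and we need to convert them into errors in time. This is not possible from every state, since a single particle left far behind has depth $1$ and may need a time of order $R$. Here we show that, starting from $\vee$, the last particles are unlikely to be left behind.

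Fix $\lambda\ge1$, and set
\[
 M:=\lceil\lambda\rceil,\qquad T':=\inf\{t:\delta(h_t)\le M\}.
\]

\begin{proposition}\label{prop:last}
There is $K=K(q)\ge2$ such that the following hold, with
\begin{equation}\label{eq:sigma}
 \sigma:=K\lambda^2\,\bT^{1/2}.
\end{equation}
\begin{enumerate}[label=(\alph*),leftmargin=7ex]
\item If $k>M$, then $\Pr[T-T'>\sigma]\le Ce^{-c\lambda}$.
\item If $k\le M$, then $\Pr[\,|T-\tau(N)|>\sigma]\le Ce^{-c\lambda}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J:=\min(k,M+1)$. Let $\Omega$ be the event that $T\le\lambda\bT$ and
\[
 |\mathcal M_j(t)|\le C\lambda\bT^{1/2}\qquad\text{for all }j\le J\text{ and }t\le\lambda\bT.
\]
Recall that $\mathcal M_j$ has bounded jumps and that $\langle\mathcal M_j\rangle_t\le Ct$. Proposition~\ref{prop:orders}(a) and Freedman's inequality \cite{Freedman} give $\Pr[\Omega^c]\le Ce^{-c\lambda}$.

Consider the gap $g_j:=\tau(x_{j+1})-\tau(x_j)$, for $j<J$. When the two particles are not adjacent, \eqref{eq:drift} gives $b_{j+1}\le1\le b_j$, so the drift of $g_j$ is nonpositive. They are adjacent at time $0$. While they are adjacent, and at any instant at which they separate, $g_j\le C$ by \eqref{eq:tau'}. Looking at the last such time before $t$, we find that on $\Omega$, $g_j(t)\le C\lambda\bT^{1/2}$ for all $t\le T$. Summing over $j$ gives
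\begin{equation}\label{eq:gaps}
 \tau(x_J(t))-\tau(x_1(t))\le C\lambda^2\bT^{1/2}\qquad\text{for all }t\le T,\text{ on }\Omega.
\end{equation}

(a) At time $T'$ there are at most $M$ particles in $[1,m]$, so $x_J>m$. The bonds $x\le m$ of positive depth are those with $x\ge x_1$. By \eqref{eq:tau'}, their contribution to $\varrho(h_{T'})$ is at most $\tau(x_J)-\tau(x_1)$, which is bounded in \eqref{eq:gaps}. Since $m\ge k>M$, the same argument applies to the rightmost $M+1$ holes and the bonds $x\ge m$. Therefore
\[
 \Pr\big[\varrho(h_{T'})>C\lambda^2\bT^{1/2}\big]\le Ce^{-c\lambda}.
\]
Also $\delta(h_{T'})\le M$. The strong Markov property at $T'$ and Proposition~\ref{prop:upper}(a) now give the claim, for $K$ large enough.

(b) Here $J=k$. Let $S\le T$ be the first time at which $x_k=N$. At this time $\delta(h_S)\le M$ and $\varrho(h_S)\le\tau(x_k)-\tau(x_1)$. As in (a), it follows that
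\[
 \Pr\big[T-S>C\lambda^2\bT^{1/2}\big]\le Ce^{-c\lambda}.
\]
By \eqref{eq:drift}, $b_k\ge1$ before time $S$. So on $\Omega$ we have $S\le\tau(N)+C\lambda\bT^{1/2}$. This gives the required upper bound on $T$.

For the lower bound, recall that $b_1\le1$ and $x_1(T)=m+1$. So on $\Omega$ we have $T\ge\tau(m+1)-C\lambda\bT^{1/2}$. It remains to note that $\tau(N)-\tau(m+1)\le Ck\le CM$, by \eqref{eq:tau'}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sect:pf}

We now combine Propositions~\ref{prop:recede} and~\ref{prop:last} to show that $T$ is concentrated. The theorem and the corollary then follow from Proposition~\ref{prop:orders}.

\subsection{Concentration of the hitting time}

\begin{proposition}\label{prop:conc}
There is $C_0=C_0(q)$ such that, for all $\lambda\ge C_0\log(2\bT)$,
\[
 \Pr\big[\,|T-\bT|>C\lambda^2\,\bT^{3/4}\big]\le Ce^{-c\lambda}.
\]
\end{proposition}

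\begin{proof}
We keep the notation $M$, $T'$ and $\sigma$ of Section~\ref{sect:last}. We write $\epsilon_\lambda$ for any deterministic quantity bounded by $C\bT^Ce^{-c\lambda}$. Finitely many such quantities appear below. We choose $C_0$ at the end, so that each of them is at most $e^{-c\lambda}\le1$, with a smaller $c$. Note that $\Ex[T^2]\le C\bT^2$, by Proposition~\ref{prop:orders}(a).

\smallskip
\emph{Step 1: two easy cases.}
If $\sigma>\bT$, then $\lambda^2\bT^{3/4}\ge c\lambda\bT$, and the claim follows from the tail bound in Proposition~\ref{prop:orders}(a).

If $k\le M$, we use Proposition~\ref{prop:last}(b). Since $\tau(N)\le CR\le C\bT$, the Cauchy--Schwarz inequality gives $|\bT-\tau(N)|\le\sigma+\epsilon_\lambda$. Hence $\Pr[\,|T-\bT|>2\sigma+1]\le Ce^{-c\lambda}$, which is enough.

From now on we assume that $\sigma\le\bT$ and $k>M$.

\smallskip
\emph{Step 2: two martingales.}
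Let $u(h):=\Ex_h[T]$ and $u'(h):=\Ex_h[T']$, so that $u'\le u\le\bT$. By \eqref{eq:mono},
\begin{equation}\label{eq:shift}
 h'\ge h-2M\quad\Longrightarrow\quad u'(h')\le u(h).
\end{equation}
Consider the c\`adl\`ag martingales
\[
 Y_t:=\Ex[T\,|\,\fil_t],\qquad W_t:=\Ex\big[(T-T'-\sigma)_+\,\big|\,\fil_t\big].
\]
We have $Y_t=t+u(h_t)$ for $t\le T$, and $Y_t=T$ for $t\ge T$. By Proposition~\ref{prop:last}(a) and Cauchy--Schwarz, $W_0\le\epsilon_\lambda$. The first time after $t$ at which $\delta\le M$ is at least $T'$. Therefore
\begin{equation}\label{eq:uu}
 u(h_t)-u'(h_t)\le\Ex[T-T'\,|\,\fil_t]\le\sigma+W_t\qquad\text{for }t<T.
\end{equation}
Let $\zeta:=\inf\{t:W_t>1\}$, and let $\til Y_t:=Y_{\min(t,\zeta)}$. By Doob's inequality, $\Pr[\zeta<\infty]\le\epsilon_\lambda$.

At a jump time $t\le T$ we have $h_{t-}\ge h_t-2$. So \eqref{eq:shift} and \eqref{eq:uu} give
\[
 u(h_{t-})-u(h_t)\le u(h_{t-})-u'(h_{t-})\le\sigma+W_{t-}.
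\]
Since $W_{t-}\le1$ for $t\le\zeta$, we conclude that
\begin{equation}\label{eq:jumps}
 \text{every downward jump of $\til Y$ has size at most }2\sigma.
\end{equation}

\smallskip
\emph{Step 3: $\til Y$ does not rise quickly.}
Let $S$ be a bounded stopping time, and let $s\in[\sigma,2\sigma]$. Let $E_s$ be the event that $h_{S+s}(x)<h_S(x)-2M$ for some $x$. We claim that
\begin{equation}\label{eq:rise}
 Y_{S+s}-Y_S\le3\sigma+W_{S+s}+\bT\,\ind_{E_s}.
\end{equation}
Indeed, if $T\le S+s$, then the left side is at most $s$. Otherwise it equals $s+u(h_{S+s})-u(h_S)$. On $E_s$ this is at most $s+\bT$. Off $E_s$, \eqref{eq:uu} and \eqref{eq:shift} give
\[
 u(h_{S+s})\le u'(h_{S+s})+\sigma+W_{S+s}\le u(h_S)+\sigma+W_{S+s}.
\]
This proves \eqref{eq:rise}.

Now let $S'$ be a stopping time with $S\le S'\le S+\sigma$. The process $t\mapsto(Y_{S+t}-Y_S-3\sigma)_+$ is a submartingale. On $\{S<\zeta\}$, optional stopping and \eqref{eq:rise} give
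\[
 \Ex\big[(\til Y_{S'}-\til Y_S-3\sigma)_+\,\big|\,\fil_S\big]\le W_S+\bT\,\Pr[E_s\,|\,\fil_S]
 \qquad\text{for every }s\in[\sigma,2\sigma].
\]
On $\{S\ge\zeta\}$ the left side is zero. By Proposition~\ref{prop:recede}, applied to the initial state $h_S$, the average of the last term over $s\in[\sigma,2\sigma]$ is at most $C\bT q^M(1+R/\sigma)\le\epsilon_\lambda$. Hence
\begin{equation}\label{eq:up}
 \Ex\big[(\til Y_{S'}-\til Y_S-3\sigma)_+\,\big|\,\fil_S\big]\le(W_S+\epsilon_\lambda)\ind_{\{S<\zeta\}}\le2.
\end{equation}

\smallskip
\emph{Step 4: $\til Y$ does not fall quickly.}
The increment $\til Y_{S'}-\til Y_S$ has conditional mean zero. So by \eqref{eq:up}, and since $\sigma\ge2$,
\[
 \Ex\big[(\til Y_{S'}-\til Y_S)_-\,\big|\,\fil_S\big]=\Ex\big[(\til Y_{S'}-\til Y_S)_+\,\big|\,\fil_S\big]\le4\sigma.
\]
Take for $S'$ the first time after $S$ at which $\til Y\le\til Y_S-8\sigma$, or $S+\sigma$ if that is earlier. We see that, given $\fil_S$, such a fall occurs within time $\sigma$ with probability at most $\frac12$. When it first occurs, the fall is at most $10\sigma$, by \eqref{eq:jumps}.

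Let $\xi_i:=\til Y_{(i+1)\sigma}-\til Y_{i\sigma}$. The event $\{\xi_i<-10j\sigma\}$ requires $j$ successive falls of this kind during $[i\sigma,(i+1)\sigma]$. Therefore
\begin{equation}\label{eq:down}
 \Pr\big[\xi_i<-10j\sigma\,\big|\,\fil_{i\sigma}\big]\le2^{-j},\qquad j\ge1.
\end{equation}

\smallskip
\emph{Step 5: summing the increments.}
Let $i_*:=\lceil\lambda\bT/\sigma\rceil$, so that $i_*\ge\lambda$. Outside an event of probability $\epsilon_\lambda$, we have $\zeta=\infty$ and $T\le i_*\sigma$, and then
\[
 T-\bT=\sum_{0\le i<i_*}\xi_i.
\]
Split $\xi_i=\xi_i'+\xi_i''$, where $\xi_i':=\min(\xi_i,3\sigma)$ and $\xi_i'':=(\xi_i-3\sigma)_+$. Since $\Ex[\xi_i\,|\,\fil_{i\sigma}]=0$,
\begin{equation}\label{eq:split}
 \sum_{i<i_*}\xi_i=\sum_{i<i_*}\big(\xi_i'-\Ex[\xi_i'\,|\,\fil_{i\sigma}]\big)+\sum_{i<i_*}\big(\xi_i''-\Ex[\xi_i''\,|\,\fil_{i\sigma}]\big).
\end{equation}
The first inequality in \eqref{eq:up} gives $\Ex[\xi_i'']\le W_0+\epsilon_\lambda$. So the second sum in \eqref{eq:split} exceeds $1$ in absolute value with probability at most $\epsilon_\lambda$.

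By \eqref{eq:down}, the terms of the first sum are martingale differences whose conditional tails decay exponentially on the scale $\sigma$. As $\lambda\le i_*$, Bernstein's inequality shows that, with probability at least $1-2e^{-\lambda}$, this sum has absolute value at most
\[
 C\sigma\sqrt{i_*\lambda}\le C\lambda\sqrt{\sigma\bT}\le C\lambda^2\,\bT^{3/4}.
\]
The last inequality uses \eqref{eq:sigma}. This completes the proof.
\end{proof}

\subsection{The exclusion process}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Recall that $R_0=1$. Given $\e\in(0,1)$, let
\[
 \lambda:=C_1\log\frac{\bT}{\e(1-\e)}.
\]
Combine Proposition~\ref{prop:conc} with Proposition~\ref{prop:orders}(b), taking $s=\lambda$ there. If $C_1=C_1(q)$ is large enough, we obtain
\[
 \TV(t)\le\e\quad\text{for }t\ge\bT+C\lambda^2\bT^{3/4},\qquad
 \TV(t)>\e\quad\text{for }0\le t\le\bT-C\lambda^2\bT^{3/4}.
\]
Since $\bT$ is of order $R$ by Proposition~\ref{prop:orders}(a), this proves (b).

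For (a), the bounds on $\trel$ and $\bT$ are in Proposition~\ref{prop:orders}. Part (b) of that proposition and Markov's inequality give $\tmix\le4\bT$. When $R$ exceeds a large constant, the bound $\tmix\ge cR$ follows from (b). Otherwise it follows from $\trel\ge c$ and the general inequality for reversible chains
\begin{equation}\label{eq:rel}
 \tmix(\e)\ge\trel\log\frac1{2\e};
\end{equation}
see \cite[Chapters~12 and~20]{LP}.

By (a), $\tmix/\trel\to\infty$ if and only if $R/R_0\to\infty$. By (b), the latter implies cutoff. Conversely, if $\tmix/\trel$ stays bounded along a subsequence, then \eqref{eq:rel} with a small fixed $\e$ rules out cutoff.
\end{proof}

\subsection{The card shuffle}

\begin{proof}[Proof of Corollary~\ref{cor:shuffle}]
For each $k$, the positions of the $k$ highest cards form the exclusion process with $k$ particles. Driving all copies of the shuffle by the same clocks induces the basic coupling on each of these projections. Start one copy from the decreasing order. Its projections start from $\vee$, and we let $T_k$ be the time at which the $k$th of them reaches $\wedge$. Set $T^*:=\max_k\Ex[T_k]$, which is of order $R^*$ by Theorem~\ref{thm:main}(a).

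After time $T_k$, the $k$th projections of all copies agree. A permutation is determined by its projections. So the total variation distance of the shuffle at time $t$ is at most $\sum_k\Pr[T_k>t]$. Apply Proposition~\ref{prop:conc} to each $k$, with $\lambda:=C_1\log(NT^*)$ and $C_1$ large. It shows that this sum tends to zero for
\[
 t=T^*+C\lambda^2(T^*)^{3/4}.
\]
Since $T^*/\log^8N\to\infty$, this time is $(1+o(1))T^*$.

In the other direction, the distance of the shuffle from equilibrium is at least that of each projection. Applying Theorem~\ref{thm:main}(b) to a value of $k$ that attains $T^*$ gives $\tmix(\e)\ge(1-o(1))T^*$ for every $\e\in(0,1)$.

Finally, if $x_*$ is a slowest bond, then $R^*/R_0\ge\min(x_*,N-x_*)$ by \eqref{eq:R}. In Example~\ref{ex:bdd}, $R^*/R_0$ is of order $N$. This proves the last two assertions.
\end{proof}

\end{document}
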